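\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\rt}{\rightarrow}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\coker}{\operatorname{coker}}
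\newcommand{\per}{\operatorname{per}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{s}[theorem]{}
\numberwithin{equation}{section}

\begin{document}

\title[Associated primes over ramified regular local rings]{Associated primes of local cohomology modules over ramified regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular local ring of dimension $d$ and let $I$ be an ideal of $R$. We prove that $\Ass H^i_I(R)$ is finite if $i\leq 2$ or $i\geq d-5$, and we give counterexamples for every other pair $(d,i)$. Thus Lyubeznik's conjecture holds for regular local rings of dimension at most eight and fails in dimension nine. We also prove that in mixed characteristic $(0,p)$ the conjecture holds, in every dimension and degree, modulo a submodule killed by a power of $p$.
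\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the following problem of Lyubeznik \cite{Lyu-1}.

\begin{s}\textbf{Conjecture:} For a regular ring $R$, an ideal $I$ and an integer $i$, the set $\Ass_R H^i_I(R)$ is finite.
\end{s}

It holds in prime characteristic \cite{HuSh}, for local rings containing $\Q$ \cite{Lyu-1}, for unramified local rings \cite{Lyu-3} and for smooth $\Z$-algebras \cite{BBLSZ}. For excellent regular $\Q$-algebras of dimension $d$, Puthenpurakal \cite{Pu} proved it in degree $d-1$ and deduced it for $d\leq 4$. Murayama \cite{Mu} later proved it for excellent locally unramified regular rings of finite dimension.

For ramified regular local rings the conjecture is false: Ma \cite{Ma} recently gave a counterexample with $d=12$ and $i=6$. In the other direction, it is known for all regular local rings of dimension at most four \cite{Mar}, and dimension five is treated in \cite{Bo}. So one wants to know exactly where the conjecture is true, and what survives where it is false. Our main result answers the first question for local rings.

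\begin{theorem}\label{main}
Let $d$ and $i$ be non-negative integers.
\begin{enumerate}[\rm (a)]
\item If $i\leq 2$ or $i\geq d-5$, then $\Ass_R H^i_I(R)$ is finite for every regular local ring $R$ of dimension $d$ and every ideal $I$.
\item If $3\leq i\leq d-6$, then for every prime $p$ there are a complete regular local ring $R$ of dimension $d$ and mixed characteristic $(0,p)$ and an ideal $I$ with $\Ass_R H^i_I(R)$ infinite.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{eight}
Lyubeznik's conjecture holds for all regular local rings of dimension $d$ if and only if $d\leq 8$.
\end{corollary}

(A five-dimensional example is suggested in \cite{Bt}, whose author notes that it conflicts with \cite{Bo}. Corollary \ref{eight} also rules it out.)

Our answer to the second question is that the failure is always confined to bounded $p$-torsion. This applies as well to Ma's example of an infinite dimensional socle.

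\begin{theorem}\label{isog}
Let $R$ be a regular local ring of mixed characteristic $(0,p)$ and let $H=H^i_I(R)$. There is a submodule $C\subseteq H$, killed by a power of $p$, such that $\Ass_R H/C$ is finite. If $R$ is complete, we may also arrange that $(H/C)_\p$ has finite dimensional socle for every prime $\p$. In particular $H/C$ is then Artinian if $H$ is supported at the maximal ideal.
\end{theorem}

The idea is to compare $R$ with an unramified ring. If $R$ is complete and ramified, then $R=S/gS$ with $S$ a power series ring over a Cohen ring. Let $J\subseteq S$ be the preimage of $I$ and set $M=H^i_J(S)$. There is an exact sequence
\begin{equation}\label{basic}
0\rt M/gM\rt H^i_I(R)\rt H^{i+1}_J(S).
\end{equation}
The last module has finitely many associated primes, so everything depends on $M/gM$. In equal characteristic one can differentiate with respect to $g$, and Kashiwara's lemma gives $M=gM$. Here $g\equiv p$ modulo the square of the maximal ideal, and there is no such derivation. The following substitute is the crucial ingredient in our proofs.

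\begin{theorem}\label{key}
Let $S=W(k)[[x_1,\ldots,x_d]]$ with $k$ algebraically closed of characteristic $p$. Let $g\in p\,W(k)^\times+\m^2$ with $g\notin pS$, and let $J$ be an ideal containing $g$. Set $M=H^i_J(S)$, and let $\Lambda$ be the largest submodule of $M$ with $g\Lambda=\Lambda$. Then:
\begin{enumerate}[\rm (a)]
\item $M/\Lambda$ is killed by a power of $p$.
\item $\Supp M/\Lambda$ has codimension at least $i+2$ in $\Spec S/pS$.
\end{enumerate}
\end{theorem}

We obtain $g$-divisible elements from perfect prisms, in which $g$ generates the distinguished ideal. For (a) we show that there are enough of them by using the de Rham comparison theorem along a tower of isogenies. For (b) we use Bhatt's theorem that absolute integral closures are Cohen--Macaulay \cite{Bh}.

Several ideas come from elsewhere. Studying local cohomology through perfections goes back to \cite{Lyu-2}, and in mixed characteristic it is the point of view of the Riemann--Hilbert functor of Bhatt and Lurie, whose results we do not use. Generic vanishing was related to towers of isogenies in \cite{BSS}. Our counterexample refines Ma's method, which combines $p$-torsion in simplicial homology \cite{SW,DSZ} with a hypersurface of Singh and Swanson \cite{SS}.

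The paper is arranged as follows. Section two collects facts on modules with a Frobenius structure. Section three gives a criterion for Theorem \ref{key}(a), and section four verifies it for ideals that come from an abelian scheme. Section five deduces Theorems \ref{key}(a) and \ref{isog}. Theorem \ref{key}(b) is proved in section six and Theorem \ref{main}(a) in section seven. The last section constructs the counterexamples.

\section{Generalities}

\begin{s}\label{setup}\emph{Setup:} Let $k$ be algebraically closed of characteristic $p$, and set $W=W(k)$ and $K=W[1/p]$. Let $(S,\m)$ be a power series ring over $W$, let $\ov S=S/pS$, and let $\varphi\colon S\rt S$ be a lift of Frobenius. Let $D=\bigoplus S\partial^{[\alpha]}$ be the ring of $W$-linear differential operators, with divided powers.

Call $g$ \emph{distinguished} if $g\in pW^\times+\m^2$ and $g\notin pS$. Fix such a $g$, and for $e\geq1$ write
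\begin{equation}\label{we}
\varphi^e(g)=g^{p^e}+pw_e.
\end{equation}
Then $w_e$ is a unit, because $\varphi^e(g)\notin\m^2$. Applying $\varphi$ gives $w_{e+1}\equiv\varphi(w_e) \pmod{p^e}$.

A module $X$ is \emph{$g$-divisible} if $X=gX$. Every module $X$ has a largest $g$-divisible submodule $\Lambda(X)$, and $\Lambda(X/\Lambda(X))=0$. If $X$ is a $D$-module then $\Lambda(X)$ is a $D$-submodule, since $\partial g^{r+1}\in gD$ for $\partial$ of order $r$.
\end{s}

\begin{s}\emph{Unit modules.} Fix a generator of $\Hom_S(\varphi_*S,S)$. A \emph{Cartier module} is a $p$-power torsion module $N$ with an $S$-linear map $\kappa\colon\varphi_*N\rt N$. By duality for $\varphi$, this amounts to a map $N\rt\varphi^*N$. If the latter is bijective, $N$ is a \emph{unit module}. The unit modules killed by $p$ are the $F$-modules of \cite{Lyu-2}. The functor $N\mapsto\widetilde N=\varinjlim\varphi^{e*}N$ from Cartier modules to unit modules is exact.

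Let $U$ be a unit module. For an $S$-submodule $X$, let $FX\subseteq U$ be the image of $\varphi^*X$. The ring $D_e=\End_{\varphi^e(S)}(S)$ acts on $U=\varphi^{e*}U$. Modulo any power of $p$ the union of the $D_e$ is $D$, so $U$ is a $D$-module. We have
\begin{equation}\label{De}
D_eX=F^e\kappa^eX,\qquad \kappa FX=X.
\end{equation}

If $N$ is a finitely generated Cartier module, the chain $\kappa^eN$ stabilizes at a submodule $N^{\rm st}$. This is \cite[2.14]{BB} when $pN=0$, and the Mittag-Leffler condition is stable under extensions. If $N\subseteq U$, then \eqref{De} gives
\begin{equation}\label{stable}
DN=\bigcup_e F^eN=DN^{\rm st}.
\end{equation}

A unit module $U$ is \emph{finite} if it is killed by a power of $p$ and $U/pU$ is $F$-finite. Finite unit modules have finite length and are stable under subquotients, extensions and localization \cite[\S\S2--3]{Lyu-2}. A Cartier module is \emph{ind-finite} if it is a union of finitely generated Cartier submodules. This property is stable under subquotients, extensions and $N\mapsto \widetilde N$. A unit module is ind-finite if and only if it is a union of finite unit submodules.

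The \v Cech complex shows that $H^i_J(S/p^s)$ is a finite unit module and that $H=H^i_{J+pS}(S)$ is a unit module. Its $p$-torsion $H[p]$ and its quotient $H/pH$ are subquotients of modules $H^*_J(\ov S)$. So they are finite, and $H$ is ind-finite.
\end{s}

\begin{s}\label{pull}\emph{Base change.} Let $a\colon S'\rt S$ be a local $W$-algebra map of power series rings, with arbitrary Frobenius lifts $\varphi'$ and $\varphi$. The maps $a\varphi'$ and $\varphi a$ agree modulo $p$. So Taylor's formula identifies the pull-backs along them of any $p$-power torsion $D$-module. Hence $a^*$ takes unit modules to unit modules. It preserves finiteness and ind-finiteness. On the \v Cech complex modulo $p^s$ the Taylor isomorphism is the obvious one. Therefore $a^*H^i_{\af}(S')\rt H^i_{\af S}(S)$ is a morphism of unit modules whenever $p\in\af$.
\end{s}

\begin{lemma}\label{div}
Let $U$ be an ind-finite unit module that is $g$-power torsion, with $U/pU$ finite. Then $p^sU$ is $g$-divisible for some $s$. If $U=pU$ then $U=gU$.
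\end{lemma}
\begin{proof}
The kernels of the surjections $U/pU\rt p^sU/p^{s+1}U$ stabilize. From that point on, an element of $p^sU\setminus p^{s+1}U$ would have infinite order. So $p^sU=p^{s+1}U$, and we may assume $U=pU$.

For a finitely generated Cartier submodule $N$, let $N^\sharp$ be the set of sequences $(u_e)_{e\geq0}$ in $N$ with $\kappa u_{e+1}=u_e$. It is an $S$-module by $c\cdot(u_e)=(\varphi^e(c)u_e)$. Let $U^\sharp=\bigcup N^\sharp$. By the Mittag-Leffler condition, $N\mapsto N^\sharp$ is exact, and $(u_e)\mapsto u_0$ maps $N^\sharp$ onto $N^{\rm st}$. In particular $U^\sharp=pU^\sharp$.

By \eqref{we}, $\varphi^e(g)$ acts on $N$ as $pw_e$ for large $e$. The rule $(u_e)\mapsto(w_eu_e)_{e\gg0}$ defines an automorphism $w$ of $N^\sharp$, and $g=pw$ on $N^\sharp$. Hence $U^\sharp=gU^\sharp$. So $\Lambda(U)$ contains every $N^{\rm st}$. By \eqref{stable} it contains every $N$.
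\end{proof}

\section{Perfect prisms and divisibility}

\begin{s}\label{star} Keep the hypotheses of \ref{setup}, and let $J$ be an ideal containing $g$. Set $M=H^i_J(S)$ and $H=H^{i+1}_{J+pS}(S)$. Let $M'$ be the image of $M$ in $M[1/p]$. We have an exact sequence of $D$-modules
\[
0\rt M'\rt M[1/p]\rt H.
\]
Set $Q=M[1/p]/\Lambda(M')$. Consider the following condition.

\medskip
\noindent $(*)$ \emph{There are an ind-finite, $g$-power torsion unit module $U$ with $U=pU$ and an $S$-linear surjection $U\rt Q$, such that $U\rt Q\rt H$ is a morphism of unit modules.}
\end{s}

\begin{lemma}\label{star-cons}
If $(*)$ holds, then $M/\Lambda(M)$ is killed by a power of $p$, and the image of $M[1/p]$ in $H$ is a unit submodule.
\end{lemma}
\begin{proof}
The second assertion is clear. Let $U_0=\ker(U\rt H)$. It maps onto $M'/\Lambda(M')$. Since $U=pU$, the module $U_0/pU_0$ is a quotient of $(U/U_0)[p]\subseteq H[p]$, so it is finite. By Lemma \ref{div} some $p^sU_0$ is $g$-divisible. Hence $p^sM'\subseteq\Lambda(M')$.

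The kernel of $M\rt M'$ is a quotient of $H^i_{J+pS}(S)$. By Lemma \ref{div}, its image in $M/\Lambda(M)$ is killed by some $p^t$. Lifting to $M$ and multiplying by $p^t$ thus defines a map $\Lambda(M')\rt M/\Lambda(M)$. Its image is $g$-divisible, hence zero. So $p^{s+t}M\subseteq\Lambda(M)$.
\end{proof}

\begin{s}\label{prism} Let $(\Ac,\xi)$ be a perfect prism \cite{BS} with $\Ac/\xi$ free of $p$-torsion. Suppose we are given a map $S\rt\Ac$ that commutes with Frobenius and sends $J$ into $\xi\Ac$. Write $g=\xi c$. Then $w_1=\delta(g)\equiv c^p\delta(\xi)$ modulo $(p,\xi)$, so $c$ is a unit. Therefore
\[
T=\Ac[1/\xi]/\Ac
\]
is $g$-divisible. It has no $p$-torsion, and $J^r$ kills $T[g^r]$. Any $\lambda\in\Ext^i_S(T,S)$, viewed as a morphism $T\rt S[i]$, factors uniquely through $R\Gamma_J(S)[i]$. So it induces a map
\[
\lambda_*\colon T\rt M,
\]
whose image lies in $\Lambda(M)$.
\end{s}

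\begin{proposition}\label{crit}
In the situation of \ref{prism}, suppose that the images of the maps $\lambda_*$ generate $M[1/p]$ over $D[1/p]$. Then $(*)$ holds.
\end{proposition}
\begin{proof}
Set $L=\Ext^i_S(T,S)$ and $T'=T[1/p]/T=H^2_{(p,\xi)}(\Ac)$. Frobenius acts bijectively on $T'$. As $S$ is $p$-complete, $L=\Ext^{i+1}_S(T',S)$. So $\lambda$ also induces $\lambda_*\colon T'\rt H$, which is compatible with $T[1/p]\rt M[1/p]\rt H$ up to a fixed sign. Let $\lambda^\varphi$ be the composite
\[
T'\xrightarrow{\varphi}\varphi_*T'\xrightarrow{\varphi_*\lambda}\varphi_*S[i+1]\rt S[i+1],
\]
where the last map is the chosen generator. By duality for $\varphi$, the map $\lambda\mapsto\lambda^\varphi$ is a bijection of $L$. By naturality, $\kappa(\lambda_*t)=\lambda^\varphi_*(\varphi^{-1}t)$ for $t\in T'$.

Put $\Tc=\bigoplus_{\lambda\in L}T$ and $N=\Tc[1/p]/\Tc$, and let $\mu\colon\Tc\rt M'$ be the sum of the $\lambda_*$. Define $\kappa$ on $N$ by sending $t$ in the summand $\lambda$ to $\varphi^{-1}t$ in the summand $\lambda^\varphi$. Then $\kappa$ is bijective, and $N\rt H$ is a map of Cartier modules.

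The natural map $D_e\otimes_SN\rt\varphi^{e*}N$ is $\varphi^{e*}$ applied to $\kappa^e\colon\varphi^e_*N\rt N$, so it is bijective. Hence $\widetilde N=D\otimes_SN$. Since $\mu(\Tc)\subseteq\Lambda(M')$, we have a map $N\rt Q$, and it extends to a $D$-linear map
\[
\theta\colon\widetilde N\rt Q.
\]
It is surjective by hypothesis. Its composite with $Q\rt H$ is the morphism of unit modules induced by $N\rt H$.

Let $Y=\ker(\Tc[1/p]\rt M[1/p])$, and let $X_0$ be its image in $N$. For $b>0$ set $X_b=F^bX_0$ and $X_{-b}=\kappa^bX_0$, inside $\widetilde N$.

\textit{Claim:} $\theta(X_b)=0$ for all $b\in\Z$.

This is clear for $b=0$. Let $b>0$. By \eqref{we}, $g$ and $\varphi^b(g)$ generate the unit ideal of $S[1/p]$. Since $Y$ is a $g$-power torsion $S[1/p]$-module, $g$ acts bijectively on both $\varphi^{b*}Y$ and $\varphi^b_*Y$. These surject onto $X_b$ and $X_{-b}$, which are therefore $g$-divisible. They also map to zero in $H$, because $X_0$ does. So $\theta$ takes them to $g$-divisible submodules of $M'/\Lambda(M')$, and the Claim follows.

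Let $N_1=\sum_{a\geq0}\kappa^aX_0$. By \eqref{De}, $F^e\kappa^aX_0=D_eX_{e-a}$. So $\theta$ kills $\widetilde{N_1}$ and factors through $U=\widetilde{N/N_1}$. This module is $p$-divisible and $g$-power torsion.

It remains to see that $N/N_1$ is ind-finite. Let $N_{r,s}\subseteq N$ be the submodule killed by $g^r$ and $p^s$. It is $\kappa$-stable when $p^{s-1}\mid r$, since then $\varphi(g^r)\equiv g^{pr}\pmod{p^s}$. As $\Tc$ is $g$-divisible, $N_{r,s}$ is the image of $p^{-s}\Tc[g^r]$. Now $\mu(\Tc[g^r])$ lies in the image of $\Ext^i_S(S/J^r,S)$, so it is finitely generated. Hence $N_{r,s}$ has finitely generated image in $N/X_0=\mu(\Tc)[1/p]/\mu(\Tc)$, and so also in $N/N_1$.
\end{proof}

\section{Ideals on an abelian scheme}

\begin{s}\label{abelian}\emph{Setup:} Let $n>2$. There is an absolutely simple ordinary abelian variety of dimension $n$ over $\F_p$ \cite[\S5]{HZ}. Let $P$ be the base change to $W$ of its Serre--Tate canonical lift. Frobenius lifts to a $W$-linear isogeny $\pi\colon P\rt P$ of degree $p^n$. Combined with the Frobenius of $W$, it gives a lift $\varphi$ of the absolute Frobenius of $P_k$.

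Let $C$ be the completed algebraic closure of $K$. Then $P_C$ is simple. Over $C$ the maps $\pi^e$ form a tower of connected \'etale covers with groups $\Gamma_e=\Gamma/p^e\Gamma$, where $\Gamma\cong\Z_p^n$.

Let $Z\subseteq P$ be a closed subscheme with non-zero ideal sheaf $\Jc$. Put $Z_e=\pi^{-e}(Z)$ and $\Ec_e=\pi^e_*\Oc_P$, and let $\omega=\Omega^n_{P/W}$. Let $S$ be the completed local ring of $P$ at the origin of $P_k$, and let $J=\Jc S$.
\end{s}

\begin{proposition}\label{global}
In the situation of \ref{abelian}, condition $(*)$ holds for every $i$ and every distinguished $g\in J$.
\end{proposition}

We use two known results. Set $A=A_{\inf}(\Oc_C)$, and let $\xi$ generate the kernel of $A\rt\Oc_C$.

\begin{s}\label{gv}\emph{Generic vanishing.} Let $\Mc$ be a holonomic $D$-module on $P_K$. Write $h_e^a(\Mc)=H^a_{\dR}(P_K,\pi^{e*}\Mc)$, where $0\leq a\leq 2n$. Let $\chi(\Mc)=\sum_a(-1)^{a-n}\dim h_0^a(\Mc)$. As $e\rt\infty$,
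\[
\dim h^a_e(\Mc)=O(1)\ \text{ for } a\neq n,\qquad \dim h^n_e(\Mc)=\chi(\Mc)p^{ne}+O(1).
\]
Moreover $\chi(\Mc)>0$ if $\Mc$ is non-zero and supported on $Z_K$.

Indeed, by the Lefschetz principle we may use \cite[2.2, 4.1, 5.2]{Sc}. The flat line bundles $\mathcal L$ for which $\Mc\otimes\mathcal L$ has cohomology outside degree $n$ form a finite union of proper linear subvarieties. On a simple abelian variety this is a finite set. The estimates follow, since $\Ec_e$ splits over $C$ into $p^{ne}$ distinct flat line bundles. A simple module with $\chi=0$ is, up to twist, pulled back from a quotient of smaller dimension. In our case it therefore has full support.
\end{s}

\begin{s}\label{comp}\emph{Comparison.} Let $Y$ be a proper $K$-scheme. Its de Rham cohomology \cite{Ha} is the cohomology of its infinitesimal site. For an affinoid perfectoid $\operatorname{Spa}(B,B^+)$ over $Y_C$, the rings $\mathbb B_{\dR}^+(B)/\xi^r$ are nilpotent thickenings of $B$ over $K$. Evaluation on them gives
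\[
\per\colon H^j_{\dR}(Y)\rt H^j(Y_{C,\text{pro\'et}},\mathbb B^+_{\dR})=H^j(Y_C,\Q_p)\otimes B^+_{\dR}.
\]
The equality comes from the primitive comparison theorem: $R\Gamma(Y_C,\F_p)\otimes\Oc_C/p\rt R\Gamma(Y_C,\Oc^+/p)$ is an almost isomorphism \cite[3.17]{S2}. The $B_{\dR}$-linear extension of $\per$ is bijective. For smooth $Y$ this is \cite[8.4]{S1}. The general case follows by descent along a smooth proper hypercover, since $\per$ is functorial on complexes; see also \cite{Gu}.
\end{s}

\begin{proof}[Proof of Proposition \ref{global}]
We verify the hypothesis of Proposition \ref{crit}. We may assume $i\leq n$. Put $j=n-i$.

\textit{Step 1: the prism.} Let $V\subseteq P$ be an affine open set. The $p$-completion of $\varinjlim\Ec_e(V)$ is $W(\Oc(V_k)_{\rm perf})$. Its completed tensor product with $\Oc_C$ over $W$ is perfectoid. Among the $p$-torsion free perfectoid algebras over this ring in which $\Jc$ vanishes, there is an initial one; see \cite[7.3]{BS} and \cite[2.1.3]{CS}. Let $\Xc(V)$ be its $A_{\inf}$.

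Thus $(\Xc(V),\xi)$ is a perfect prism over $A$. It receives compatible maps from all $\Ec_e(V)$, and $\Jc$ maps into $(\xi)$. The map from the completion of $\Oc(V)$ commutes with Frobenius. By the universal property the construction commutes with completed localization. So the sheaves $\Xc/(p^s,\xi^r)$ and $\Nc=H^2_{(p,\xi)}(\Xc)$ are quasi-coherent on $P$. Write $R\Gamma(\Xc)$ for the \v Cech complex of a finite affine cover.

Take $V$ containing the origin of $P_k$, and let $\Ac$ be the $(p,\xi)$-completion of $\Xc(V)\otimes_{\Oc(V)}S$. The map $\Oc(V_k)\rt\ov S$ is flat and relatively perfect. So $\Ac$ is as in \ref{prism}, and $T[1/p]/T=\Nc\otimes S$.

\textit{Step 2: functionals.} Let $Z_\infty=\varprojlim Z_{e,C}$, an object of the pro-\'etale site of the adic space of $Z_C$. The universal property gives a map $R\Gamma(\Xc)\rt R\Gamma(Z_\infty,\mathbb A_{\inf})$; all complexes here are $(p,\xi)$-completed. By \ref{comp} and passage to the limit, the map
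\[
\iota\colon R\Gamma(Z_\infty,\Z_p)\mathbin{\wh\otimes}A\rt R\Gamma(Z_\infty,\mathbb A_{\inf})
\]
is an almost isomorphism modulo $(p,\xi)$. Let $\varpi\in\Oc_C^\flat$ be a pseudo-uniformizer. Then $\iota$ becomes an isomorphism after completed tensor product with the flat ideal $([\varpi^{1/p^\infty}])$. So there is an $A$-linear morphism $\iota'$ in the opposite direction with $\iota'\iota=[\varpi]$.

An element $\gamma=(\gamma_e)$ of $\varprojlim H_j(Z_{e,C},\Z_p)$ defines a morphism $R\Gamma(Z_\infty,\Z_p)\rt\Z_p[-j]$. Composing, we obtain an $A$-linear morphism
\[
\psi_\gamma\colon R\Gamma(\Xc)\rt A[-j].
\]
For $\alpha\in H^j_{\dR}(Z_{e,K})$, let $\ov\alpha\in H^j(P_K,\Ec_e/\Jc^r\Ec_e)$ be its value on the $r$-th infinitesimal neighborhood of $Z_{e,K}$. The map $\Ec_e/\Jc^r\Ec_e\rt\Xc/\xi^r$ maps the thickenings of \ref{comp}, over $Z_\infty$, functorially to this neighborhood. So the image of $\ov\alpha$ is the pull-back of $\per\alpha$ to $Z_\infty$. Hence
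\begin{equation}\label{period}
\psi_\gamma(\ov\alpha)=[\varpi]\,\langle\gamma_e,\per\alpha\rangle\quad\text{in } B_{\dR}^+/\xi^r.
\end{equation}

\textit{Step 3: sections.} Choose $e$, $r$, $\gamma$ and a $W$-linear map $\nu\colon A/\xi^r\rt W$. Then $\nu\psi_\gamma$ gives a morphism $R\Gamma(P,\Ec_e/\Jc^r\Ec_e)\rt W[-j]$. By Grothendieck duality this is a class
\[
\eta\in\Ext^i_P(\Ec_e/\Jc^r\Ec_e,\omega).
\]
We call such classes \emph{special}. A special class determines a section of $\Ec_e^\vee\otimes\omega\otimes\mathcal H^i_Z(\Oc_P)$. We claim that its coordinates over $S$ lie in the image of some $\lambda_*$.

Embed $(A/\xi^r)\otimes K/W$ in $A'=H^2_{(p,\xi)}(A)$ by dividing by $\xi^r$. Extend $\nu\otimes1$ to a map $A'\rt K/W$. The composite
\[
R\Gamma(P,\Nc)=R\Gamma(\Xc)\otimes^L_AA'\xrightarrow{\psi_\gamma}A'[-j]\rt (K/W)[-j]\rt W[1-j]
\]
is dual to a morphism $\Nc\rt\omega[i+1]$. Over $S$, after trivializing $\omega$, this is an element $\lambda$ of $\Ext^{i+1}_S(T[1/p]/T,S)=\Ext^i_S(T,S)$. By construction, the restriction of $\lambda$ along $\xi^{-r}\colon(\Ec_e/\Jc^r\Ec_e)\otimes S\rt T$ is $\pm\eta$. So $\eta(b)=\pm\lambda_*(b/\xi^r)$ for each local section $b$ of $\Ec_e$. This proves the claim.

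Let $\Mc=\mathcal H^i_Z(\Oc_{P_K})$, and let $\Mc_0$ be the $D$-submodule generated by the local coordinates of all special classes. It now suffices to prove that $\Mc_0=\Mc$.

\textit{Step 4: the special classes span almost everything.} Since $\Ec_e^\vee\otimes\omega=\pi^e_*\omega$, a special class of level $e$ gives an element of $H^i_{Z_e}(P_K,\omega)$. This maps to
\[
H^{n+i}_{Z_e}(P_K,\Omega^\bullet)=H^j_{\dR}(Z_{e,K})^\vee;
\]
see \cite[II.5]{Ha} for the duality. The resulting functional is $\alpha\mapsto\pm\nu\psi_\gamma(\ov\alpha)$. Let $V_e$ be the $K$-span of these functionals. We claim that $V_e$ has codimension $o(p^{ne})$.

The maps $\nu$ separate the elements of $B_{\dR}^+/\xi^r$, because $A/\xi^r$ is $p$-complete and torsion free. So if $V_e$ kills $\alpha$, then \eqref{period} gives $\langle\gamma_e,\per\alpha\rangle=0$ for all $\gamma$. By \ref{comp}, the codimension of $V_e$ is at most the codimension of the span of the $\gamma_e$ in $H_j(Z_{e,C},\Q_p)$.

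By the Lefschetz principle and a triangulation, there is a bounded complex $G$ of finite free $\Z_p[[\Gamma]]$-modules such that $G\otimes\Z_p[\Gamma_e]$ computes the homology of $Z_{e,C}$. Also $H_j(G)=\varprojlim H_j(Z_{e,C},\Z_p)$. Choose $a\in\Z_p[[\Gamma]]$, not divisible by $p$, such that all homology modules of $G[1/pa]$ are free.

If $\rho$ is a character of $\Gamma_e$ with $\rho(a)\neq0$, then $H_j(G)\otimes\rho=H_j(G\otimes\rho)$. So the $\gamma_e$ span the whole $\rho$-part. Every other character contributes at most the rank of $G_j$ to the codimension. The number of those characters is
\[
\dim\Q_p[\Gamma_e]/(a)\leq\dim\F_p[[t_1,\ldots,t_n]]/(\ov a,t_1^{p^e},\ldots,t_n^{p^e})=O(p^{(n-1)e}).
\]
The claim follows.

\textit{Step 5: conclusion.} Let $\mathcal G=R\underline\Gamma_Z(\Oc_{P_K})$, a complex with holonomic cohomology. Consider
\[
H^{n+i}_{Z_e}(P_K,\Omega^\bullet)=h_e^{n+i}(\mathcal G)\rt h_e^{n+i}(\tau_{\geq i}\mathcal G)\leftarrow h_e^n(\Mc).
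\]
By \ref{gv}, both maps have kernel and cokernel of bounded dimension. So Step 4 gives $\dim V_e=\chi(\Mc)p^{ne}+o(p^{ne})$.

On the other hand, the image of a special class in the middle term comes from its section of $\omega\otimes\pi^{e*}\Mc_0$. It therefore comes from $h^n_e(\Mc_0)$. Thus $\dim V_e\leq\chi(\Mc_0)p^{ne}+O(1)$. We get $\chi(\Mc/\Mc_0)\leq0$, and $\Mc_0=\Mc$ by \ref{gv}.
\end{proof}

\section{Proof of Theorems \ref{key}(a) and \ref{isog}}

We prove a more precise form of Theorem \ref{key}(a).

\begin{theorem}\label{finite}
In the situation of Theorem \ref{key}, $M/\Lambda(M)$ is a finite unit module.
\end{theorem}
\begin{proof}
We first show that the conclusions of Lemma \ref{star-cons} hold.

The $D[1/p]$-module $M[1/p]$ is finitely generated \cite{Lyu-3,NB}. By Popescu's theorem \cite{Po}, $S$ is a filtered colimit of smooth $W$-algebras. So there are a smooth $W$-algebra $S_0\rt S$, an ideal $J_0$ with $J_0S=J$, and $g_0\in J_0$ mapping to $g$, with two properties:
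\begin{enumerate}[\rm (i)]
\item $g_0\in pW^\times+\m_0^2$, where $\m_0$ is the preimage of $\m$;
\item a set of generators of $M[1/p]$ comes from $H^i_{J_0}(S_0)[1/p]$.
\end{enumerate}
By the chain rule, the $S$-span of the image of $H^i_{J_0}(S_0)[1/p]$ is a $D$-submodule. So it is all of $M[1/p]$.

Let $S_1$ be the completion of $S_0$ at $\m_0$. Embed $\Spec S_0$ in $\mathbb A^n_W$ with $n>2$, sending $\m_0$ to the origin. The completed local ring of $\mathbb A^n_W$ there is $S_1[[y_1,\ldots,y_c]]$, and the ideal of $\Spec S_0/J_0$ extends to $(J_0,y)$. Choose \'etale coordinates at the origin of the abelian scheme $P$. They identify $S_1[[y]]$ with the ring of \ref{abelian}, and $(J_0,y)$ with the ideal of a closed subscheme of $P$. By Proposition \ref{global}, $(*)$ holds for $S_1[[y]]$, $(J_0,y)$ and $g_0$ in degree $i+c$. Let $U$ be the unit module it provides.

Now pull back along $a\colon S_1[[y]]\rt S[[y]]$, where $\varphi(y_l)=y_l^p$ on the target. The map on local cohomology becomes surjective after inverting $p$, and the image of a $g_0$-divisible module spans a $g$-divisible module. By \ref{pull}, $a^*U$ gives $(*)$ for $S[[y]]$, $(J,y)$ and $g$ in degree $i+c$.

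The modules $M$ and $H$ for this ideal are those for $J$, tensored over $W$ with the free module $H^c_{(y)}(W[y])$. This is compatible with $F$. So Lemma \ref{star-cons} shows that $p^sM\subseteq\Lambda(M)$ for some $s$, and that the image $M''$ of $M[1/p]$ in $H$ is a unit submodule.

Next, $X=M/p^sM$ is the preimage of $M''$ under the connecting map $H^i_J(S/p^s)\rt H$. So $X$ is a finite unit module, and $M/\Lambda(M)=X/\Lambda(X)$. A module killed by $p^s$ is $g$-divisible if and only if it is $\varphi(g)$-divisible. Hence $F\Lambda(X)\subseteq\Lambda(X)$. By \eqref{De}, $\Lambda(X)=F\kappa\Lambda(X)$. Since $\varphi$ is faithfully flat, $\kappa\Lambda(X)$ is $g$-divisible. Thus $\Lambda(X)=F\Lambda(X)$ is a unit submodule.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isog}]
For unramified $R$ take $C=0$ \cite{Lyu-3}. Suppose $R$ is complete and ramified. Write $R=S/gS$, where $S=V[[x_1,\ldots,x_d]]$ with $V$ a Cohen ring, and $g\in p+(x)^2$. Take $C=M/gM$ in \eqref{basic}.

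Let $k$ be an algebraic closure of $V/pV$. There is a faithfully flat map $S\rt W(k)[[x]]$, so Theorem \ref{key}(a) shows that $C$ is killed by a power of $p$. The module $H/C$ embeds in $H^{i+1}_J(S)$, which has finitely many associated primes and finite Bass numbers \cite{Lyu-3}.

For general $R$, intersect $H\subseteq H\otimes\wh R$ with the submodule just constructed for $\wh R$.
\end{proof}

\section{Proof of Theorem \ref{key}(b)}

Let $R=S/gS$ and $j=d+1-i$. Removing the minimal primes of height greater than $i$ does not change $H^i_J(S)$. So we assume that $J$ is radical and that all its minimal primes have height at most $i$.

Regard $M/pM$ as a submodule of $H^i_J(\ov S)$, and let $\ov\Lambda$ be the image of $\Lambda$ in it. By part (a) and Nakayama's lemma, it suffices to show that $\ov\Lambda_\p=(M/pM)_\p$ for each prime $\p$ of $\ov S$ of height at most $i+1$.

\begin{s}\label{adm} Let $R^+$ be the absolute integral closure of $R$. A sum of two primes of $R^+$ is prime \cite{Ar}. Call a ring $B=R^+/(\q_1\cap\q_2)$ \emph{admissible} if $\q_1$ and $\q_2$ are primes, possibly equal, lying over minimal primes of $JR$, and
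\[
p\notin\q_1+\q_2,\qquad \dim R^+/(\q_1+\q_2)\geq j-1.
\]
Bhatt's theorem \cite[5.1]{Bh} says that $H^a_\m(R^+/\q)=0$ for $a<\dim R^+/\q$. We have $\dim R^+/\q_l\geq j$ for $l=1,2$. So Mayer--Vietoris gives $H^a_\m(B)=0$ for $a<j$.

Write $B$ as the union of its finite $R$-subalgebras $B_\alpha$. Let $I_\alpha$ be the image of
\[
\Ext^i_{\ov S}(B_\alpha/p,\ov S)\rt\Ext^i_{\ov S}(\ov S/J\ov S,\ov S)\rt H^i_J(\ov S).
\]
This is a finitely generated Cartier submodule, $\kappa$ being dual to the Frobenius of $B_\alpha/p$. The $F$-submodules $DI_\alpha$ decrease with $\alpha$. By finite length they stabilize, at a value which we denote by $\mathfrak h(B)$.
\end{s}

\begin{lemma}\label{source}
If $B$ is admissible, then $\mathfrak h(B)\subseteq\ov\Lambda$.
\end{lemma}
\begin{proof}
The perfection of the prism $(S,g)$, taken modulo $g$, is the $p$-completion of an integral extension of $R$. So it maps to the $p$-completion $\wh{R^+}$. This gives a map $S\rt A_{\inf}(\wh{R^+})$ under which $g$ generates the distinguished ideal \cite[3.9, 3.10]{BS}.

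Let $\Ac$ be the fiber product of $A_{\inf}(\wh{R^+/\q_1})$ and $A_{\inf}(\wh{R^+/\q_2})$ over $A_{\inf}(\wh{R^+/(\q_1+\q_2)})$. Then $g$ is a non-zerodivisor on $\Ac$, and $\Ac/g=\wh B$. Let $T=\Ac[1/g]/\Ac$.

By local duality and \ref{adm}, $\Ext^{i+1}_S(\wh B,S)=0$. The successive quotients of the filtration $T[g^r]$ are copies of $\wh B$. Hence both maps
\[
\Ext^i_S(T,S)\rt\Ext^i_S(\wh B,S)\rt\Ext^i_{\ov S}(B/p,\ov S)
\]
are surjective. Since $\lambda_*(1/g)\in\Lambda$ for all $\lambda$, the image of the last module in $H^i_J(\ov S)$ lies in $\ov\Lambda$. By Matlis duality this image is $\bigcap_\beta I_\beta$.

Choose $\alpha$ with $DI_\alpha=\mathfrak h(B)$. For each $\beta\geq\alpha$ we have $I_\alpha\subseteq F^eI_\beta$ for some $e$, and so $I_\alpha^{\rm st}\subseteq I_\beta$. Thus $I_\alpha^{\rm st}\subseteq\ov\Lambda$. Now apply \eqref{stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}(b)]
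Let $\mathfrak h$ be the sum of all $\mathfrak h(B)$. We show that $\mathfrak h_\p\supseteq(M/pM)_\p$ when $\p$ has height at most $i+1$. There is nothing to prove in height less than $i$.

\textit{Height $i$.} By the Hartshorne--Lichtenbaum theorem we may assume that $\p$ is minimal over $J\ov S$. Then $H^i_J(\ov S)_\p$ is a simple $F$-module. The preimage of $\p$ in $S$ has height $i+1$, so it properly contains a minimal prime of $J$, and that prime does not contain $p$. Let $\q$ lie over it, and let $B=R^+/\q$. The Frobenius-fixed element $1$ survives in each $(B_\alpha/p)_\p$. By duality $\mathfrak h(B)_\p\neq0$. So $\mathfrak h_\p=H^i_J(\ov S)_\p$.

\textit{Height $i+1$.} Choose a flat local extension $S_\p\rt S'$ with $\p S'=\m'$, where $S'$ is complete with algebraically closed residue field. Then $R'=S'/gS'$ is regular. Let $\Omega$ be the punctured spectrum of $S'/JS'$, and let $\Omega_0=\Omega\cap V(p)$. Every component of $\Spec S'/JS'$ has dimension at least two, so it meets $\Omega_0$.

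By the previous case, $H^i_J(\ov{S'})/\mathfrak hS'$ is supported at $\m'$. As an $F$-module it is therefore a sum of copies of $E=H^{i+1}_{\m'}(\ov{S'})$. So it suffices to show that an $F$-module map $\epsilon\colon H^i_J(\ov{S'})\rt E$ which kills $\mathfrak h$ also kills $M/pM$.

By local duality, such maps correspond to Frobenius-fixed elements of $H^1_{\m'}(\ov{S'}/J\ov{S'})$. By Artin--Schreier theory these are the locally constant functions $\epsilon\colon\Omega_0\rt\F_p$, modulo constants. Since $\epsilon$ kills $\mathfrak h(B)$, it dies in $H^1_{\m'}(B_\alpha/p\otimes_S S')$ for large $\alpha$. In other words, it becomes constant on the punctured spectrum of each local factor of $B_\alpha/p\otimes_S S'$.

\textit{Claim:} $\epsilon$ extends to a locally constant function on $\Omega$.

Let $Y_1$ and $Y_2$ be components of $\Spec S'/JS'$, possibly equal, with a common point $z\notin V(p)$. Embed $R^+$ in $R'^+$ and choose a prime $\mathfrak z$ of $R'^+$ over $z$. By going down there are primes $\q_1',\q_2'\subseteq\mathfrak z$ over the generic points of $Y_1$ and $Y_2$. Set $\q_l=\q_l'\cap R^+$.

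The contraction of $z$ to $S$ has height at most $i+1$, so $B=R^+/(\q_1\cap\q_2)$ is admissible. The map from $B_\alpha\otimes_SS'$ to the local ring $R'^+/(\q_1'\cap\q_2')$ factors through one local factor. The spectrum of that factor surjects onto a set containing $Y_1\cup Y_2$. Hence $\epsilon$ is constant on $(Y_1\cup Y_2)\cap\Omega_0$.

If a component $Y$ lies in $V(p)$, then $Y\cap\Omega_0$ is irreducible. So $\epsilon$ takes a single value on every component. Two components that meet in $\Omega$, whether in $\Omega_0$ or outside it, have the same value. This proves the Claim.

Idempotents lift along nilpotent thickenings. So $\epsilon$ lifts to $\varprojlim_r H^1_{\m'}(S'/J^rS')$, which is the Matlis dual of $H^{i+1}_J(S')$. Thus $\epsilon$ factors through the connecting map $H^i_J(\ov{S'})\rt H^{i+1}_J(S')$, which kills $M/pM$.
\end{proof}

\section{Proof of Theorem \ref{main}(a)}

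We need a version of the Hartshorne--Lichtenbaum theorem for $F$-modules.

\begin{lemma}\label{HL}
Let $O$ be a complete regular local ring of characteristic $p$ with separably closed $F$-finite residue field. Let $f\in O$ be a prime element. If $N$ is an $F$-finite $F$-module with $\Supp N\subseteq V(f)$ and $\dim\Supp N\leq1$, then $N=fN$.
\end{lemma}
\begin{proof}
We may assume that $N$ is simple. Let $E$ be the injective hull of the residue field. If $N$ is supported at the closed point, it is injective and we are done.

Otherwise $\Supp N=V(\q)$ with $\dim O/\q=1$, and $N_\q$ is injective. There is an exact sequence of $F$-modules
\[
0\rt N\rt N_\q\xrightarrow{(\ell_1,\ldots,\ell_r)}E^r\rt0.
\]
The Matlis dual $G=\Hom_O(N_\q,E)$ is a flat and $\q$-adically separated $O_\q$-module. It carries the Frobenius action $\ell\mapsto F^*\ell$, which fixes the $\ell_a$. The dual of $N/fN$ is the kernel of $(O/f)^r\rt G/fG$.

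We claim that the $\ell_a$ are independent in $G/\q G$ over the residue field of $O_\q$. Take a shortest relation with one coefficient equal to $1$, and compare it with its Frobenius image. This shows that its coefficients lie in $\F_p$. So there is a non-zero fixed element $\ell\in\q G$. But then $\ell\in\q^{[p^e]}G$ for all $e$, which is impossible.

By flatness the $\ell_a$ are independent in $G/fG$ over $(O/f)_\q$. As $O/f$ is a domain, the kernel above is zero.
\end{proof}

\begin{proposition}\label{three}
With hypotheses as in \ref{setup}, let $X$ be a finite unit module that is $g$-power torsion. If $\dim\Supp X\leq3$, then $\Ass X/gX$ is finite.
\end{proposition}
\begin{proof}
Suppose not. Then there is a prime $\p$ such that infinitely many associated primes of $X/gX$ contain $\p$ and are dense in $V(\p)$. Since $S$ is local, $\dim S/\p\geq2$. So $\dim\Supp X_\p\leq1$.

By \emph{shrinking} we mean replacing $(S,\p)$ by an affine \'etale neighborhood. Unit modules make sense there, as $\varphi$ extends modulo each power of $p$. We obtain a contradiction by showing that $\Ass X/gX\subseteq\{\p\}$ after shrinking.

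\textit{Step 1: good modules.} Shrink so that $S/\p$ is regular and $\p=(p,z_1,\ldots,z_c)$ has height $c+1$. Let $E=H^{c+1}_\p(S)$, and let $\wh S$ be the $\p$-adic completion. Call a module \emph{good} if, after shrinking, it is $\Hom(Y,E)$ for a finitely generated $\wh S$-module $Y$. A good module embeds in some $E^r$, so its only possible associated prime is $\p$.

By generic freeness we may shrink so that $\operatorname{gr}_\p Y$ is free over $S/\p$. Since $R\Hom(S/\p,E)=S/\p$, we then have $\Ext^a(Y,E)=0$ for $a>0$, and $\Hom(\Hom(Y,E),E)=Y$. So a map of good modules is dual to a map of finitely generated modules. Applying the same remark to the kernel, image and cokernel of that map, we see that kernels and cokernels of maps between good modules are good.

Let $N$ be a finite unit module supported on $V(\p)$. Kashiwara's argument, with divided powers, gives $N=\bigoplus_\alpha\partial_z^{[\alpha]}N_0$, where $N_0=(0:_Nz)$. The module $N_0$ has a finite filtration by submodules of $F$-finite $F$-modules over $S/\p$ \cite[3.1]{Lyu-2}. So it is finitely generated after shrinking. Shrinking again, $N$ is a finite sum of modules $E[p^s]$. Thus $N$ is good. It is also $g$-divisible, because $g$ is a non-zerodivisor on $\wh S/p^s$.

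\textit{Step 2: the components of the support.} Shrink so that $g$ factors in $\ov S$ into elements $f_a$ that are prime in the strict henselization at $\p$. By excellence they remain prime in its completion. Let $\Sigma_b$ be the components of $\Supp X$ that properly contain $V(\p)$. Write $g=h_bh_b'$ in $\ov S$, where $h_b$ collects the factors vanishing on $\Sigma_b$, and lift $h_b'$ to $S$.

Let $N$ be an $F$-finite $F$-module supported on $\Sigma_b$, and let $f_a$ divide $h_b$. By Lemma \ref{HL}, $(N/f_aN)_\p=0$. After shrinking, $f_aN$ contains a root of $N$. It then contains all Frobenius pull-backs of the root, so $N=f_aN$. (This argument is from \cite{HNB,KZ}.) Thus, after shrinking,
\begin{equation}\label{hprime}
gN=h_b'N.
\end{equation}

Choose $y\in\p$ vanishing on no $\Sigma_b$. Shrink so that $\Supp X\cap V(y)=V(\p)$, so that distinct $\Sigma_b$ meet only in $V(\p)$, and so that $\Sigma_b\cap V(h_b')\subseteq V(\p)$. Then $X[1/y]=\bigoplus V_b$, where $V_b$ is supported on $\Sigma_b$ and $h_b'$ acts bijectively on $V_b$. Applying \eqref{hprime} to the $p$-adic graded pieces of $V_b$ gives $V_b=gV_b$.

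\textit{Step 3: conclusion.} Set $\Delta=H^1_{(y)}(X)$. Let $\Delta_b$ be the image of $V_b$ in $\Delta$, and let $V_b^\circ=\ker(V_b\rt\Delta_b)$. By Step 1, $\Delta$ and the $\Delta_b$ are good, and $H^0_{(y)}(X)$ is $g$-divisible. The snake lemma gives
\[
X/gX=\coker\Big(\bigoplus V_b[g]\rt\Delta[g]\Big).
\]
Suppose $p^sX=0$. By \eqref{hprime}, $(h_b')^s$ kills $V_b^\circ/gV_b^\circ$. So the image of $V_b[g]$ contains $(h_b')^s\Delta_b[g]$. It equals this module, because $h_b'$ is bijective on $V_b[g]$. Hence $X/gX$ is the cokernel of the map $\bigoplus\Delta_b[g]\rt\Delta[g]$ given by the elements $(h'_b)^s$. So it is good, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
The case $i\leq2$ is known for all regular rings; see \cite[\S8]{Pu}. Let $i\geq d-5$. By \cite{HuSh,Lyu-1,Lyu-3} we may assume that $R$ is ramified.

Finiteness of associated primes descends along faithfully flat maps. So we may assume $R=S/gS$, with $S$ and $g$ as in Theorem \ref{key}. By Theorem \ref{finite}, $X=M/\Lambda$ is a finite unit module. By Theorem \ref{key}(b), $\dim\Supp X\leq d-(i+2)\leq3$. Since $M/gM=X/gX$, Proposition \ref{three} shows that $\Ass M/gM$ is finite. The result follows from \eqref{basic} and \cite{Lyu-3}.
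\end{proof}

\section{Dimension nine}

In this section we prove Theorem \ref{main}(b). Replacing $R$ by $R[[z]]$, and $I$ by $IR[[z]]$ or by $(I,z)$, turns an example for $(d,i)$ into one for $(d+1,i)$ or $(d+1,i+1)$. So it is enough to treat $(d,i)=(9,3)$.

\begin{s}\textbf{Construction:} Let $k=\ov{\F}_p$. Let $\mathcal K$ be a triangulation of the space obtained by attaching a disc to a circle along a map of degree $p$. Thus $H_1(\mathcal K,\Z)=\Z/p$. Send the vertices of $\mathcal K$ to general vectors in $k^5$. Each triangle then spans a subspace of dimension three. Let $J_0\subseteq k[x_1,\ldots,x_5]$ be the ideal of the union of these subspaces.

The ideal $J_0$ has height two. Choose a homogeneous system of parameters $a,b,c_1,c_2,c_3$ with $a,b\in J_0$, and set
\[
f=su^2a^2+tuavb+sv^2b^2.
\]
Let $S=W[[x_1,\ldots,x_5,s,t,u,v]]$. Let $g=p+\tilde f$, where $\tilde f\in\m^2$ lifts $f$, and let $J$ be the preimage of $J_0\ov S$. Then $g\in J$ is distinguished, and $R=S/gS$ is a regular local ring of dimension nine.
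\end{s}

\begin{proposition}
The set $\Ass_RH^3_{JR}(R)$ is infinite.
\end{proposition}
\begin{proof}
Let $\mathcal P$ be the poset of intersections of our subspaces. We first compute the homology of $\mathcal P_{>0}$. It is homotopy equivalent to the nerve of the corresponding family of planes in $\mathbb P^4$.

By general position, any two of the planes meet. Three or more of them meet only if their triangles have a common vertex. So this nerve is obtained from the nerve of the triangles of $\mathcal K$ by adding an edge for each pair of disjoint triangles. Hence $H_1(\mathcal P_{>0},\Z)$ is the sum of $\Z/p$ and a free group.

For $L\in\mathcal P$ of codimension $c$, let $\p_L\supseteq J$ be the corresponding prime, of height $c+1$. Set $\Delta_L=H^{c+1}_{\p_L}(S)$. This is the only non-zero local cohomology module with support in $\p_L$. It is $p$-divisible, so it is $g$-divisible by Lemma \ref{div}.

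We use the Mayer--Vietoris spectral sequence of the arrangement, as in \cite{AGZ}. The complex $R\Gamma_J(S)$ is the homotopy colimit over $\mathcal P$ of the $R\Gamma_{\p_L}(S)$, as one checks on indecomposable injective modules. Filtering by the dimension of $L$ gives a spectral sequence of unit modules, with $\widetilde H_q(\mathcal P_{>L};\Delta_L)$ in total degree $c-q$. It degenerates, because the modules $\Delta_L$ for distinct $L$ have no composition factor in common.

So $M=H^3_J(S)$ has a filtration with factors $\widetilde H_{c-3}(\mathcal P_{>L};\Delta_L)$, and the factor for $L=0$ is a quotient of $M$. For $c\leq4$ the groups $\widetilde H_{c-3}(\mathcal P_{>L},\Z)$ and $\widetilde H_{c-4}(\mathcal P_{>L},\Z)$ are free, so the factor is a sum of copies of $\Delta_L$. For $L=0$, the universal coefficient theorem shows that the factor is the sum of $\Delta_0[p]$ and copies of $\Delta_0$. Therefore
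\[
M/gM=\Delta_0[p]/g\Delta_0[p]=H^5_{(x)}(\ov S/f\ov S).
\]

The ring $\ov S$ is finite and free over $k[[a,b,c_1,c_2,c_3,s,t,u,v]]$. Over that subring, $M/gM$ is a sum of copies of
\[
H^2_{(a,b)}\big(k[[a,b,s,t,u,v]]/(f)\big)\otimes_kH^3_{(c)}(k[c_1,c_2,c_3]).
\]
By \cite[4.1]{SS} the first factor has infinitely many associated primes. (That result is stated for the graded ring; its associated primes are homogeneous and persist in the completion.) So $\Ass M/gM$ is infinite. By \eqref{basic}, $M/gM$ is a submodule of $H^3_{JR}(R)$.
\end{proof}

\end{document}
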